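\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}

\newcommand{\Sc}{{\bf S}^1}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\PGLk}{\widetilde{\mathrm{PGL}}{}^k_2({\bf R})}
\newcommand{\Hau}{\mathcal H^1}
\DeclareMathOperator{\diam}{diam}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\title[Locally discrete groups]{Classification of locally discrete groups of diffeomorphisms of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for \(r=2,3,\ldots,\infty,\omega\), a finitely generated subgroup of \(\Diff^r(\Sc)\) which is locally discrete in the \(C^r\) category is virtually free, or \(C^r\) conjugate to a uniform lattice in a finite covering of \(\mathrm{PGL}_2(\R)\), or topologically conjugate to a group of isometries. This settles the ``Missing Piece'' Conjecture, and implies that every minimal finitely generated group of analytic circle diffeomorphisms is Lebesgue ergodic.
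\end{abstract}

\maketitle

\section{Introduction}

A group of circle diffeomorphisms is locally discrete when its nontrivial elements cannot approach the identity on an interval. Analytic groups without this property can be studied through the local flows in their closure. Finitely generated locally discrete groups are instead expected to resemble Fuchsian groups: they should be virtually free, or else analytically conjugate to a uniform lattice in the group \(\PGLk\) of projective transformations of the \(k\)-fold covering of \(\R P^1\).

Deroin \cite{Deroin} obtained the second conclusion for expanding analytic groups, those in which every point is expanded by some element. Without this hypothesis, the dichotomy is known for analytic groups with an exceptional minimal set (Ghys \cite{Ghys87}), for those with infinitely many ends (Alvarez et al.\ \cite{AFKMMNT}), and for those which are one-ended, finitely presented and of bounded torsion (Filimonov and Kleptsyn \cite{FK}, combined with \cite{AFKMMNT,Deroin}). The case of general one-ended groups is the ``Missing Piece'' Conjecture of \cite{AFKMMNT}, see also \cite[Conjecture 1.11]{ABFKMMT}.

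In this note we remove the expansion hypothesis from Deroin's theorem, together with analyticity and finite generation. Our main result (Theorem \ref{t: classification}) states that a subgroup of \(\Diff^r(\Sc)\), \(r\geq 2\), which is locally discrete in the \(C^r\) category is of one of three types: all its finitely generated subgroups are virtually free, or it is \(C^r\) conjugate to a uniform lattice in some \(\PGLk\), or it is topologically conjugate to a group of isometries containing an irrational rotation. The last type disappears under the stronger \(C^1\) notion of discreteness used in the conjecture, which is therefore true, even in class \(C^2\) (Corollary \ref{c: missing piece}). The statement fails in class \(C^{1+\alpha}\) for \(\alpha<1\). Together with the work of Deroin, Kleptsyn and Navas \cite{DKN09,DKN18}, the classification gives the analytic case of the Ghys--Sullivan conjecture that minimal finitely generated groups are ergodic (Corollary \ref{c: ergodicity}). We do not prove the \(C^2\) case of that conjecture.

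We give to an edge of the Cayley graph near \(g\) a length comparable to the derivative \(Dg(x)\), and we complete, in the manner of Floyd \cite{Floyd}. Local discreteness forces the resulting boundary to have locally finite length; this step adapts the ``growing trees'' of \cite{DKN18}. When the group has one end, we show that the boundary is connected by rectifiable arcs, and that cross-ratios are not distorted along these arcs. This yields an invariant projective structure. The idea of deriving such a structure from one-endedness comes from the version of Duminy's theorem in \cite{AFKMMNT}, where the non-expandable points are assumed to be fixed points. We use neither the convergence group theorem nor the differentiable rigidity of Fuchsian groups (Ghys \cite{Ghys93}, see also Asaoka \cite{Asaoka}).

\vspace{0.3cm}

{\bf Organisation of the paper.} Section \ref{s: groups} reduces the problem to one-ended groups. Sections \ref{s: metric}, \ref{s: distortion} and \ref{s: discreteness} introduce the metric and express local discreteness in terms of it. The core of the argument is the study of the boundary in sections \ref{s: length} and \ref{s: one end}, from which section \ref{s: projective} derives the projective structure. Section \ref{s: special} treats three special kinds of actions, and section \ref{s: classification} concludes.

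\section{Index of notations}

\begin{itemize}
\item \(\Sc=\R/\Z\); \(r\in\{2,3,\ldots\}\cup\{\infty,\omega\}\)
\item \(Dg\) derivative of \(g\); \(Ng=D^2g/Dg\)
\item \(G\) subgroup of \(\Diff^r(\Sc)\), with identity \(e\) and orientation preserving part \(G^+\)
\item \(S\) finite symmetric generating set; \(b\) bound for \(Ds\) and \(|Ns|\), \(s\in S\)
\item \(h_x(g)=Dg(x)\) height of \(g\); \(d_x\) derivative metric
\item \(B_x(R)\) ball of \((G,d_x)\); \(V_x(R)\) interval of bounded distortion
\item \(X_x\) completion of \((G,d_x)\); \(\partial_x=X_x\setminus G\) its boundary
\item \(Q(R,\varepsilon)\) finite subset of \(G\) given by Lemma \ref{l: finiteness}
\item \(\Lambda\) minimal set; \(f,p,\lambda,U\) a contraction, its fixed point, multiplier and domain
\item \(\Hau=\lim_{\delta\to0}\Hau_\delta\) one-dimensional Hausdorff measure, where \(\Hau_\delta\) is the infimum of the sums of diameters over countable covers by sets of diameter at most \(\delta\)
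\end{itemize}

\section{Preliminaries of geometric group theory}\label{s: groups}

Let \(G\) be generated by a finite symmetric set \(S\not\ni e\). We use the {\bf Cayley graph} with edges \(\{g,sg\}\), \(s\in S\). An infinite group \(G\) is {\bf one-ended} if the two parts of any partition of \(G\) into two infinite sets are joined by infinitely many edges. Equivalently, after removing any finite set of vertices, one connected component contains all but finitely many vertices. Finite and virtually cyclic groups count as {\bf virtually free}. A virtually free group is never one-ended.

The next statement is due to Dinamarca, Escayola, Kim and Koberda \cite[Theorem 5.1]{DEKK}, and has its origin in \cite{Ghys87}. We include a proof for completeness.

\begin{proposition}\label{p: reduction}
A finitely generated group \(G\subset\mathrm{Homeo}_+(\Sc)\) which has no finitely generated one-ended subgroup is virtually free.
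\end{proposition}

\begin{proof}
Let \(\Sigma\) be a compact connected oriented surface of genus \(\gamma\) with \(n\) boundary curves, and let \(\rho:\pi_1\Sigma\to G\) be a morphism. Lift to \(\R\) the images of standard generators. The product \(\prod[\tilde a_i,\tilde b_i]\prod\tilde c_j\) is the translation by an integer, and the Euler number of \(\rho\) is this integer minus the sum of the translation numbers of the \(\tilde c_j\). It is additive under cutting \(\Sigma\) along simple closed curves, and it vanishes if \(\rho\) has finite image.

We show by induction on \(3\gamma+n\) that it vanishes as soon as the boundary curves have images of finite order. If the image of \(\rho\) is infinite, it has more than one end. By Stallings' theorem \cite{Stallings}, it acts on a tree, without inversion or global fixed point, and with finite edge stabilizers. Take an equivariant map from the universal covering of \(\Sigma\) to the tree which sends each boundary component to a vertex and is transverse to the midpoints of the edges. The preimage of the midpoints projects to finitely many disjoint simple closed curves, whose images by \(\rho\) have finite order. One of them is neither contractible nor parallel to the boundary, since otherwise a component of their complement would carry \(\pi_1\Sigma\), which would fix a vertex. Cut along this curve and apply the induction hypothesis.

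In particular the integral Euler class of \(G\) vanishes on \(H_2(G,\Z)\), so it lies in the finite group \(\mathrm{Ext}(H_1(G,\Z),\Z)\). A finite subgroup of order \(n\) is conjugate to a group of rotations, and the restriction of the Euler class to it has order \(n\). Hence the finite subgroups of \(G\) have bounded order. By Linnell's theorem \cite{Linnell}, a finitely generated group with this property is the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups are finitely generated and have at most one end. Here the vertex groups must be finite, so \(G\) is virtually free.
\end{proof}

\section{The derivative metric}\label{s: metric}

From here to the end of section \ref{s: special}, \(G\) is a finitely generated subgroup of \(\Diff^r_+(\Sc)\). We fix \(S\), and \(b\geq1\) such that \(b^{-1}\leq Ds\leq b\) and \(|Ns|\leq b\) for all \(s\in S\).

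\begin{definition}
Let \(x\in\Sc\). The {\bf\em height} of \(g\in G\) is \(h_x(g)=Dg(x)\), and the {\bf\em mass} of a subset of \(G\) is the sum of the heights of its elements. Give to each edge of the Cayley graph a length equal to the sum of the heights of its two vertices. The resulting path metric \(d_x\) on \(G\) is the {\bf\em derivative metric}. For \(R\geq1\), we put \(B_x(R)=\{g\in G\mid d_x(e,g)<R\}\).
\end{definition}

An edge at \(g\) has length at most \((1+b)h_x(g)\). The sum of the heights along a nontrivial path is at most its length. In particular heights are at most \(R\) on \(B_x(R)\), and
\begin{equation}\label{eq: height}
h_x(g)+h_x(g')\leq d_x(g,g')\quad\text{if }g\neq g'.
\end{equation}
The chain rule gives
\begin{equation}\label{eq: similarity}
d_x(ug,vg)=Dg(x)\,d_{g(x)}(u,v),
\end{equation}
and therefore
\begin{equation}\label{eq: product}
|d_x(e,ug)-d_x(e,g)|\leq Dg(x)\,d_{g(x)}(e,u).
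\end{equation}
For a fixed \(u\), the distance \(d_y(e,u)\) is bounded independently of \(y\).

Let \(X_x\) be the completion of \((G,d_x)\), and call \(\partial_x=X_x\setminus G\) the {\bf boundary}. By \eqref{eq: height}, the points of \(G\) are isolated in \(X_x\), and \(h_x\) extends to a \(1\)-Lipschitz function whose zero set is \(\partial_x\). By \eqref{eq: similarity}, right multiplication by \(g\) extends to a similarity from \(X_{g(x)}\) onto \(X_x\), which sends boundary onto boundary.

\section{Bounded distortion in balls}\label{s: distortion}

The estimates of this section are the classical ones of Schwartz and Sullivan, compare \cite[\S2.1]{DKN18}. Let \(V_x(R)\) be the closed interval of center \(x\) and radius \(1/(4bR)\).

\begin{lemma}\label{l: distortion}
For \(g\in B_x(R)\) and \(y\in V_x(R)\), we have
\[\left|\log\frac{Dg(y)}{Dg(x)}\right|\leq 2bR|y-x|<\log 2.\]
In particular \(|g(V_x(R))|\leq h_x(g)\) and \(B_x(R)\subset B_y(2R)\). Moreover, given \(\kappa>1\), we have \(\kappa^{-1}d_x\leq d_y\leq\kappa d_x\) on \(B_x(R)\) for all \(y\) close enough to \(x\).
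\end{lemma}

\begin{proof}
Take a path \(e=g_0,\ldots,g_n=g\) of length less than \(R\). If the estimate holds for \(g_0,\ldots,g_{n-1}\), then the left hand side for \(g_n\) is at most
\[b\sum_{i<n}|g_i([x,y])|\leq 2b|y-x|\sum_{i<n}h_x(g_i)\leq 2bR|y-x|.\]
The estimate follows by induction. Almost minimizing paths between points of \(B_x(R)\) stay in \(B_x(3R)\), so \(d_y\leq\exp(6bR|y-x|)d_x\) on \(B_x(R)\) for \(y\in V_x(3R)\). For the opposite inequality, exchange \(x\) and \(y\) and replace \(R\) by \(2R\).
\end{proof}

\begin{lemma}\label{l: compactness}
For every \(R\) there is \(\delta>0\) such that the maps
\[\varphi_{x,g}(t)=\frac{g(x+t)-g(x)}{Dg(x)},\qquad x\in\Sc,\ g\in B_x(R),\]
form a relatively compact subset of \(C^r([-\delta,\delta])\). For \(r=\omega\), we mean that they extend to a bounded family of holomorphic functions on the disc \(|t|<\delta\).
\end{lemma}

\begin{proof}
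Take a path as above, and write \(g_{i+1}=s_ig_i\), \(h_i=h_x(g_i)\) and \(\varphi_i=\varphi_{x,g_i}\). Then
\begin{equation}\label{eq: nonlinearity}
N\varphi_{x,g}=\sum_{i<n}h_i\cdot Ns_i\big(g_i(x)+h_i\varphi_i\big)\,D\varphi_i,\qquad \sum_{i<n}h_i\leq R.
\end{equation}
Suppose \(r\) is finite, and put \(\delta=1/(4bR)\). The family is bounded in \(C^1\) by Lemma \ref{l: distortion}. If it is bounded in \(C^k\) with \(k<r\), then \eqref{eq: nonlinearity} bounds \(N\varphi_{x,g}\) in \(C^{k-1}\), so the family is bounded in \(C^{k+1}\). It is thus bounded in \(C^r\). The derivatives of order \(r-2\) of the functions \(Ns_i(g_i(x)+h_i\varphi_i)D\varphi_i\) then have a common modulus of continuity. By \eqref{eq: nonlinearity}, so do the \(D^r\varphi_{x,g}\), and Ascoli's theorem applies. This also settles \(r=\infty\).

If \(r=\omega\), the generators extend to a strip \(|\mathrm{Im}\,z|<\eta\), on which \(Ds\neq0\) and \(|Ns|\leq b'\) for some \(b'\geq1\). Put \(\delta=\min(1/(4b'R),\eta/(2R))\). If for \(i<n\) the map \(g_i\) extends to the disc \(|z-x|<\delta\) with \(|Dg_i|\leq2h_i\), then it sends this disc into the strip. So \(g_n\) extends to the disc, \(|Ng_n|\leq 2b'R\) by \eqref{eq: nonlinearity}, and \(|Dg_n|\leq2h_n\). We conclude by induction.
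\end{proof}

\section{Local discreteness}\label{s: discreteness}

\begin{definition}
A group of circle diffeomorphisms is {\bf\em locally discrete in the \(C^r\) category} if no sequence of nontrivial elements converges to the identity in the \(C^r\) topology on a nonempty open interval. For \(r=\omega\), convergence means uniform convergence of holomorphic extensions to a common complex neighborhood.
\end{definition}

For \(r=\omega\) this is the notion used in \cite{Deroin}. The condition passes to subgroups, and it gets weaker as \(r\) increases. From now on \(G\) is assumed to satisfy it.

\begin{lemma}\label{l: finiteness}
For \(R\geq1\) and \(\varepsilon>0\), the following set is finite:
\[Q(R,\varepsilon)=\{g\in G\mid g\in B_x(R)\text{ and }Dg(x)\geq\varepsilon\text{ for some }x\in\Sc\}.\]
\end{lemma}

\begin{proof}
Suppose it contains distinct elements \(g_n\), with corresponding points \(x_n\). By Lemma \ref{l: compactness} we may assume that \(x_n\), \(g_n(x_n)\), \(Dg_n(x_n)\in[\varepsilon,R]\) and \(\varphi_{x_n,g_n}\) all converge. Near \(\lim x_n\), the maps \(g_n\) then converge in the \(C^r\) topology to a local diffeomorphism. So \(g_{n+1}^{-1}g_n\) tends to the identity on a smaller neighborhood, a contradiction.
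\end{proof}

\begin{lemma}\label{l: counting}
For every \(R\) there is \(C_R\) such that the following holds for all \(x\in\Sc\) and \(t>0\). Let \(F=\{g\in B_x(R)\mid t\leq h_x(g)\leq4t\}\). Then each point of \(\Sc\) belongs to \(g(V_x(R))\) for at most \(C_R\) elements \(g\in F\), and the mass of \(F\) is at most \(C_R\).
\end{lemma}

\begin{proof}
Suppose that \(g(y)=v(y')\) with \(g,v\in F\) and \(y,y'\in V_x(R)\), and put \(u=v^{-1}g\). Lemma \ref{l: distortion} gives \(1/16\leq Du(y)\leq16\), and by \eqref{eq: product}
\[d_y(e,u)\leq d_y(e,g)+Du(y)\,d_{y'}(e,v)<34R.\]
So \(g\in vQ(34R,1/16)\), which bounds the multiplicity. The bound on the mass follows, since \(|g(V_x(R))|\geq h_x(g)|V_x(R)|/2\).
\end{proof}

\section{The boundary has locally finite length}\label{s: length}

In sections \ref{s: length}, \ref{s: one end} and \ref{s: projective} we assume that \(G\) preserves no probability measure. It then has a unique minimal set \(\Lambda\), which is the circle or a Cantor set. By Sacksteder's theorem, in the form given in \cite{DKN07}, some \(f\in G\) has a fixed point \(p\in\Lambda\) with \(\lambda=Df(p)<1\). We fix an open interval \(U\ni p\) with \(\sup_U Df<1\). By \eqref{eq: similarity}, the distances \(d_y(f^n,f^{n+1})\) decay exponentially, uniformly in \(y\in U\). Consequently, if \(u\in G\) and \(u(y)\in U\), then
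\begin{equation}\label{eq: ray}
f^nu\text{ converges to a point of }\partial_y,\quad\text{and}\quad \sup_{n\geq0}d_y(e,f^nu)\leq C(u),
\end{equation}
where \(C(u)\) does not depend on \(y\).

Fix \(x\in\Lambda\), and write \(h=h_x\). A set \(F\subset G\) is {\bf \(A\)-separated} if
\[d_x(g,g')>A\,(h(g)+h(g'))\quad\text{for all distinct }g,g'\in F.\]
Lemma \ref{l: counting} bounds the mass at each scale of heights. For separated sets, we can bound the mass of all the scales together.

\begin{lemma}\label{l: packing}
For every \(R\) there are \(A\) and \(M\) such that every \(A\)-separated subset of \(B_x(R)\) has mass at most \(M\).
\end{lemma}

\begin{proof}
Put \(V=V_x(R)\). Since \(\Lambda\) is compact and minimal, there are a finite set \(W\subset G\) and \(\varepsilon>0\) such that every interval of length at most \(\varepsilon\) meeting \(\Lambda\) is sent into \(V\) by an element of \(W\). Choose \(K\geq1\) such that
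\begin{equation}\label{eq: K}
K^{-1}\leq Dw(y)\leq K\quad\text{and}\quad d_y(e,w)\leq K\qquad\text{for all }w\in W,\ y\in\Sc.
\end{equation}
We may assume \(\varepsilon\leq1/(4K)\). Put \(A=6KR\). Only finitely many elements of \(B_x(R)\) have height greater than \(\varepsilon\). So it suffices to bound the mass \(m\) of a finite nonempty \(A\)-separated set \(F\subset B_x(R)\) on which \(h\leq\varepsilon\).

For \(g\in F\), choose \(w_g\in W\) such that \(\hat g=w_gg\) sends \(V\) into \(V\). For \(y\in V\) we have
\[\frac{h(g)}{2K}\leq D\hat g(y)\leq\frac12\quad\text{and}\quad d_y(e,\hat g)\leq2R+2Kh(g)\leq\frac{5R}2.\]
By \eqref{eq: product} and induction, every product \(u\) of elements \(\hat g\) satisfies \(d_y(e,u)\leq5R\) for all \(y\in V\). For such a product, possibly empty, we get
\[d_x(g,u\hat g)=h(g)\,d_{g(x)}(e,uw_g)\leq h(g)(K+5KR)\leq Ah(g).\]
As \(F\) is \(A\)-separated, the element \(u\hat g\) determines \(g\). Hence the products \(\hat g_n\cdots\hat g_1\), for \((g_1,\ldots,g_n)\in F^n\), are pairwise distinct.

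They form a subset of \(B_x(6R)\) of mass at least \((m/2K)^n\). Their heights lie between \((\min_Fh/2K)^n\) and \(1\), so by Lemma \ref{l: counting} this mass is \(O(n)\). Therefore \(m\leq2K\).
\end{proof}

In the other direction, paths produce separated sets of large mass.

\begin{lemma}\label{l: paths}
Let \(A\geq b+2\) and \(0<\rho<1\). Suppose that \(u_1,\ldots,u_m\in B_x(R)\) have heights at most \(\rho\) and mutual distances greater than \(4A^2\rho\). Then \(B_x(R)\) contains a finite \(A\)-separated set of mass at least \(m\rho/(6A)\), on which \(h\leq A\rho\).
\end{lemma}

\begin{proof}
By \eqref{eq: height}, \(d_x(u_i,e)>\rho\). Follow a path in \(B_x(R)\) from \(u_i\) to \(e\), and stop at the first vertex at distance at least \(\rho\) from \(u_i\). Let \(E_i\) be the set of vertices visited. All but the last have height at most \(\rho\), by \eqref{eq: height}. So all of them have height at most \(A\rho\) and lie within \(A\rho\) of \(u_i\).

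Go through \(E_i\) in order of nonincreasing height, and keep a vertex whenever it is \(A\)-separated from those already kept. We obtain an \(A\)-separated set \(F_i\) such that for each \(v\in E_i\) there is \(g\in F_i\) with \(h(v)\leq h(g)\) and \(d_x(v,g)\leq2Ah(g)\). The edges at \(v\) have length at most \(Ah(g)\). Hence the real intervals of center \(d_x(u_i,g)\) and radius \(3Ah(g)\), for \(g\in F_i\), cover \([0,\rho]\), and \(F_i\) has mass at least \(\rho/(6A)\). The sets \(E_i\) are at mutual distances greater than \(4A^2\rho-2A\rho\geq2A^2\rho\), so \(\bigcup F_i\) is \(A\)-separated.
\end{proof}

\begin{proposition}\label{p: finite length}
Closed bounded subsets of \(X_x\) are compact, and \(\Hau\) is finite on bounded subsets of \(\partial_x\).
\end{proposition}

\begin{proof}
Given \(R\), take \(A\) and \(M\) from Lemma \ref{l: packing}; we can increase \(A\) so that \(A\geq b+2\). Let \(0<\rho<1\). A family as in Lemma \ref{l: paths} has at most \(6AM/\rho\) members. So the set \(\{g\in B_x(R)\mid h(g)\leq\rho\}\) is covered by at most \(6AM/\rho\) closed balls of \(X_x\) of radius \(4A^2\rho\). The rest of \(B_x(R)\) is finite, so \(B_x(R)\) is totally bounded. The same balls cover \(\{\xi\in\partial_x\mid d_x(e,\xi)<R\}\), whose measure is thus at most \(48A^3M\).
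\end{proof}

\section{The boundary of a one-ended group}\label{s: one end}

In this section and the next one we assume in addition that \(G\) is one-ended. We keep \(x\in\Lambda\). A continuum is a nonempty compact connected set.

\begin{lemma}\label{l: continua}
The boundary \(\partial_x\) is nonempty. If \(\xi\in\partial_x\) and \(R>d_x(e,\xi)\), then
\[Z(R)=\{\zeta\in\partial_x\mid d_x(e,\zeta)\leq R\}\]
contains a continuum which joins \(\xi\) to the sphere \(\{d_x(e,\cdot)=R\}\).
\end{lemma}

\begin{proof}
The orbit of \(x\) meets \(U\), so \(\partial_x\neq\emptyset\) by \eqref{eq: ray}. Next, \(d_x\) is unbounded. Indeed, if \(G=B_x(R')\), then all derivatives are at most \(2R'\) on \(V_x(R')\). But this interval contains a point \(v(p)\) with \(v\in G\), at which \(vf^{-n}v^{-1}\) has derivative \(\lambda^{-n}\).

Suppose that the component of \(\xi\) in the compact set \(Z(R)\) misses the sphere. Then so does some open and closed subset \(Y\ni\xi\) of \(Z(R)\). The set \(Y\) is compact and open in \(\partial_x\). Choose \(\rho>0\) such that all the points of \(\partial_x\setminus Y\) are at distance greater than \(\rho\) from \(Y\), and put \(O=\{g\in G\mid d_x(g,Y)<\rho\}\). This set is infinite. It is bounded, so \(G\setminus O\) is infinite too.

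Since \(G\) is one-ended, there are distinct elements \(g_n\in O\) having neighbors \(g_n'\notin O\). By Proposition \ref{p: finite length} we may assume that \(g_n\) converges. The limit is in \(\partial_x\) and within \(\rho\) of \(Y\), hence in \(Y\). Since \(d_x(g_n,g_n')\leq(1+b)h(g_n)\to0\), we get \(g_n'\in O\) for large \(n\), a contradiction.
\end{proof}

\begin{lemma}\label{l: low mass}
There is \(R_0\) such that, for all \(A\geq b+2\) and \(0<\rho<1\), the ball \(B_x(R_0)\) contains a finite \(A\)-separated set of mass at least \(1/(30A^3)\), on which \(h\leq A\rho\).
\end{lemma}

\begin{proof}
By Lemma \ref{l: continua}, the function \(d_x(e,\cdot)\) takes on \(\partial_x\) all the values in some interval \([R_0-2,R_0-1]\). So \(Z(R_0-1)\) contains at least \(1/(5A^2\rho)\) points at mutual distances at least \(5A^2\rho\). Approximate them by elements of \(G\) and apply Lemma \ref{l: paths}.
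\end{proof}

\begin{corollary}\label{c: minimal}
The action of \(G\) on \(\Sc\) is minimal.
\end{corollary}

\begin{proof}
Otherwise \(\Lambda\) is a Cantor set, and \(V_x(R_0)\) contains a component \(J\) of \(\Sc\setminus\Lambda\). The elements of \(B_x(R_0)\) that send \(J\) to a given component \(J'\) have heights between \(|J'|/(2|J|)\) and \(2|J'|/|J|\). By Lemma \ref{l: counting} there are at most \(C_{R_0}\) of them. Summing over \(J'\), we see that \(B_x(R_0)\) has finite mass. The mass of its part where \(h\leq A\rho\) then tends to \(0\) with \(\rho\), contrary to Lemma \ref{l: low mass}.
\end{proof}

The following inequality is the analogue of a classical property of the Hausdorff measure of self-similar sets.

\begin{proposition}\label{p: density}
Every compact set \(E\subset\partial_x\) satisfies \(\Hau(E)\leq\diam E\).
\end{proposition}

\begin{proof}
Suppose not, and choose \(\kappa>1\) such that \(\tau=\kappa^{-1}\Hau(E)-\kappa\diam E>0\). Let \(R\) be such that \(E\) lies in the closure of \(B_x(R)\). By Lemma \ref{l: distortion}, there is a neighborhood \(V\) of \(x\) such that \(\kappa^{-1}d_x\leq d_y\leq\kappa d_x\) on \(B_x(R)\) for \(y\in V\). Choose a finite set \(W\subset G\) such that the sets \(w^{-1}(V)\), \(w\in W\), cover the circle, and choose \(K\) as in \eqref{eq: K}. Put \(A=\max(b+2,K(1+\kappa R))\).

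For \(g\in G\), take \(\hat g\in Wg\) with \(\hat g(x)\in V\). By \eqref{eq: similarity}, the map \(u\mapsto u\hat g\) multiplies the \(d_x\)-distances in \(B_x(R)\) by factors between \(\kappa^{-1}h(\hat g)\) and \(\kappa h(\hat g)\), and it sends \(B_x(R)\) within \(Ah(g)\) of \(g\). Its extension to the closure sends \(E\) to a compact set \(E_g\subset\partial_x\), which lies within \(Ah(g)\) of \(g\) and satisfies
\[\Hau(E_g)-\diam E_g\geq\tau h(\hat g)\geq\tau h(g)/K.\]

Given \(0<\rho<1\), let \(F\) be the set provided by Lemma \ref{l: low mass}. The sets \(E_g\), \(g\in F\), are pairwise disjoint, have diameter at most \(\delta=2A^2\rho\), and lie in \(Z=Z(R_0+A^2)\). Therefore
\[\Hau_\delta(Z)\leq\Hau\Big(Z\setminus\bigcup_{g\in F}E_g\Big)+\sum_{g\in F}\diam E_g\leq\Hau(Z)-\frac{\tau}{30A^3K}.\]
Since \(\Hau(Z)\) is finite, we get a contradiction by letting \(\rho\) tend to \(0\).
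\end{proof}

\begin{proposition}\label{p: geodesic}
If \(y\) is in the orbit of \(p\), any two points \(\xi,\xi'\in\partial_y\) are joined in \(\partial_y\) by an arc of length \(d_y(\xi,\xi')\).
\end{proposition}

\begin{proof}
By \eqref{eq: similarity} we can assume \(y=p\). Call two points of \(\partial_p\) equivalent if they lie in a common continuum of \(\partial_p\).

\vspace{0.2cm}

\noindent{\bf Claim 1 --} \textit{There are at most two equivalence classes.}

Given three inequivalent points \(\xi_i\) and a large \(R\), Lemma \ref{l: continua} gives three disjoint continua in \(Z(R)\), of measures at least \(R-d_p(e,\xi_i)\). But \(\Hau(Z(R))\leq2R\) by Proposition \ref{p: density}.

\vspace{0.2cm}

\noindent{\bf Claim 2 --} \textit{There is only one class.}

Right multiplication by \(f\) induces a similarity \(T\) of \(\partial_p\) onto itself, of ratio \(\lambda<1\). Let \(o\) be its fixed point. By Claim 1, \(T^2\) preserves each class. So any \(\xi\) is joined to \(T^2\xi\) by a continuum \(Y\), and then \(\{o\}\cup\bigcup_{n\geq0}T^{2n}Y\) is a continuum joining \(\xi\) to \(o\).

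\vspace{0.2cm}

A metric continuum of finite measure \(\Hau\) is arcwise connected, and the length of an arc is its measure \cite[\S4.4]{AT}. So distinct points \(\xi,\xi'\) are the endpoints of an arc \(\alpha\subset\partial_p\), whose length is at most \(\diam\alpha\) by Proposition \ref{p: density}. The subarc between two points that realize the diameter already has length at least \(\diam\alpha\). Hence it is the whole of \(\alpha\), and the length of \(\alpha\) is \(d_p(\xi,\xi')\).
\end{proof}

\section{The invariant projective structure}\label{s: projective}

For a quadruple \(z=(z_1,\ldots,z_4)\) of distinct points of an interval, we write
\[[z]=\frac{(z_1-z_3)(z_2-z_4)}{(z_1-z_4)(z_2-z_3)}.\]

\begin{lemma}\label{l: cross ratio}
There is a nondecreasing function \(\mu\), with \(\mu(t)\to0\) as \(t\to0\), such that \(\big|\log([s(z)]/[z])\big|\leq|J|\,\mu(|J|)\) for every \(s\in S\) and every such quadruple in an interval \(J\subset\Sc\).
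\end{lemma}

\begin{proof}
Lift \(s\) to \(\R\). The logarithm of its difference quotient,
\[L(t,t')=\log\int_0^1Ds(t'+\theta(t-t'))\,d\theta,\]
is of class \(C^1\) and invariant under translation by \((1,1)\). So \(\partial_1L\) is uniformly continuous on \(|t-t'|\leq1\). The quantity to be estimated is \(\int_{z_2}^{z_1}\big(\partial_1L(t,z_3)-\partial_1L(t,z_4)\big)\,dt\).
\end{proof}

\begin{proposition}\label{p: projective}
The group \(G\) preserves a unique \(\R P^1\)-structure of class \(C^r\) on \(\Sc\).
\end{proposition}

\begin{proof}
The sums \(Nf^n=\sum_{i<n}(Nf\circ f^i)Df^i\) converge uniformly on \(U\). By \eqref{eq: ray} and Lemma \ref{l: compactness}, after shrinking \(U\), the limit \(\psi=\lim\lambda^{-n}(f^n-p)\) is therefore a \(C^r\) diffeomorphism from \(U\) onto an interval. It is the usual linearizing chart of \(f\). The charts \(\psi\circ u\), for \(u\in G\), form a \(G\)-invariant atlas of the circle, by Corollary \ref{c: minimal}. We prove that its transition maps are projective.

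Let \(x\in u^{-1}(U)\cap v^{-1}(U)\), and let \(R=\max(1,C(u),C(v))\), with the notation of \eqref{eq: ray}. Take an open interval \(I\ni x\) in \(u^{-1}(U)\cap v^{-1}(U)\) of length at most \(1/(12bR)\), and a point \(y\in I\) in the orbit of \(p\). Then \(I\subset V_y(3R)\). By Proposition \ref{p: geodesic}, the limits of \(f^nu\) and \(f^nv\) in \(X_y\) are joined by an arc \(\alpha\subset\partial_y\) of length at most \(2R\), possibly reduced to a point. This arc stays within \(2R\) of \(e\).

Divide \(\alpha\) into \(m\) parts of equal length. Approximate the division points within \(m^{-2}\) by elements of \(G\), using \(f^nu\) and \(f^nv\) for the endpoints, with some \(n\geq m\). Join consecutive elements by paths of length at most \(2R/m+3/m^2\). We obtain a path \(f^nu=g_0,\ldots,g_l=f^nv\) whose vertices lie within \(\varepsilon_m=2R/m+4/m^2\) of \(\alpha\), and so have height at most \(\varepsilon_m\). For large \(m\), this path has length at most \(3R\) and lies in \(B_y(3R)\).

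Lemma \ref{l: distortion} gives \(|g_i(I)|\leq h_y(g_i)\). For every quadruple \(z\) of distinct points of \(I\), Lemma \ref{l: cross ratio} then yields
\[\left|\log\frac{[f^nv(z)]}{[f^nu(z)]}\right|\leq\mu(\varepsilon_m)\sum_{i<l}h_y(g_i)\leq3R\,\mu(\varepsilon_m).\]
Letting \(m\to\infty\), we get \([\psi v(z)]=[\psi u(z)]\). So the two charts differ on \(I\) by a projective map.

For uniqueness, consider any invariant structure. In its charts \(f\) is projective with multiplier \(\lambda\), so it has a chart \(\chi\) near \(p\) with \(\chi\circ f=\lambda\chi\) and \(D\chi(p)=1\). Then \(\chi=\lambda^{-n}\chi\circ f^n\to\psi\), so \(\chi=\psi\) near \(p\). By invariance and minimality the two structures agree.
\end{proof}

The passage to a lattice is as in the last section of \cite{Deroin}.

\begin{corollary}\label{c: lattice}
The group \(G\) is \(C^r\) conjugate to a uniform lattice in \(\PGLk\) for some \(k\geq1\).
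\end{corollary}

\begin{proof}
Let \(\widetilde G\) be the group of all lifts to \(\R\) of elements of \(G\). A developing map \(\R\to\R P^1\) is equivariant under a morphism \(\mathrm{hol}:\widetilde G\to\mathrm{PSL}_2(\R)\). It lifts to an embedding of \(\R\) in the universal covering of \(\R P^1\), so the kernel of \(\mathrm{hol}\) is cyclic. The translation by \(1\) is central in \(\widetilde G\), and nontrivial elements of \(\mathrm{PSL}_2(\R)\) have abelian centralizers. If this translation had nontrivial image, \(G\) would thus be solvable, and would preserve a probability measure.

So the developing map descends to a covering \(\Sc\to\R P^1\) of some degree \(k\), and conjugates \(G\) into \(\PGLk\). The image is discrete, by local discreteness. Its projection to \(\mathrm{PSL}_2(\R)\) is a finitely generated one-ended Fuchsian group. It is cocompact, since the other finitely generated Fuchsian groups are virtually free.
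\end{proof}

\section{Finite orbits, irrational rotation numbers and expansion}\label{s: special}

In this section \(G\subset\Diff^r_+(\Sc)\) is only assumed to be finitely generated and locally discrete in the \(C^r\) category. Recall that if \(G\) preserves a probability measure, then it has a finite orbit or contains an element of irrational rotation number. By Denjoy's theorem such an element is topologically conjugate to a rotation, so in the second case \(G\) is topologically conjugate to a group of rotations. See \cite{Navas} for these facts.

The first statement is a variant of Hector's lemma, which concerns analytic groups (see \cite[\S2.2]{AFKMMNT}).

\begin{proposition}\label{p: finite orbit}
If \(G\) has a finite orbit, then it is virtually cyclic.
\end{proposition}

\begin{proof}
Passing to a subgroup of finite index, we may assume that \(G\) is nontrivial and has a global fixed point. Let \((0,\beta)\) be a component of the complement of the set of global fixed points, after a translation of the coordinate. On \([0,\beta]\), put \(T=\min_{s\in S}s\) and \(\Delta(z)=z-T(z)\). Then \(T\) is an increasing homeomorphism, \(T^{-1}=\max_{s\in S}s\), both are \(b\)-Lipschitz, and \(\Delta>0\) on \((0,\beta)\).

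Fix \(y\in(0,\beta)\), and put \(J=[T(y),y]\). For each \(z\in J\), write \(z_n=T^n(z)\) and \(\Delta_n=\Delta(z_n)\), choose \(s_n\in S\) with \(s_n(z_n)=z_{n+1}\), and put \(g_n^z=s_{n-1}\cdots s_0\). Since \(s_n\geq T\), we have \(s_n(z_{n-1})-s_n(z_n)\geq\Delta_n\) and \(s_n(z_n)-s_n(z_{n+1})\leq\Delta_{n+1}\). Hence
\[\exp(-b\Delta_{n-1})\frac{\Delta_n}{\Delta_{n-1}}\leq Ds_n(z_n)\leq\exp(b\Delta_n)\frac{\Delta_{n+1}}{\Delta_n}.\]
Multiply these inequalities, and use \(\sum\Delta_n\leq1\) and \(\Delta_n\leq b\Delta_{n-1}\). We find \(C\) such that
\begin{equation}\label{eq: descent}
C^{-1}\Delta(z_n)\leq Dg_n^z(z)\leq C\Delta(z_n)\quad\text{and}\quad d_z(e,g_n^z)\leq C\qquad(z\in J,\ n\geq0).
\end{equation}

Next, for every \(g\in G\),
\begin{equation}\label{eq: ratio}
Dg(t)\,\Delta(t)/\Delta(g(t))\longrightarrow1\quad\text{as }t\to0^+.
\end{equation}
It suffices to check this for \(g\in S\). If some generator has derivative different from \(1\) at \(0\), it holds because \(\Delta(t)/t\) has a positive limit. Otherwise it holds because \(|g(t)-t|\leq b\Delta(t)\), while the Lipschitz constant of \(\Delta\) on \([0,t]\) tends to \(0\) with \(t\).

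Fix \(L\), and then a large \(n\). If \(g\) has word length at most \(L\), we can write \(g(T^n(y))=T^m(z)\) with \(z\in J\) and \(|m-n|\leq L\). The element \(u=(g_m^z)^{-1}gg_n^y\) sends \(y\) to \(z\). If \(n\) is large enough in terms of \(L\), then \eqref{eq: descent}, \eqref{eq: ratio} and \eqref{eq: product} give
\[1/(2C^2)\leq Du(y)\leq2C^2\quad\text{and}\quad d_y(e,u)\leq d_y(e,gg_n^y)+2C^3<C+1+2C^3.\]
By Lemma \ref{l: finiteness}, \(u\) belongs to a finite set independent of \(L\). Since \(u\) and \(m\) determine \(g\), the group \(G\) has at most linear growth. Such a group is virtually cyclic \cite{Gromov}.
\end{proof}

\begin{proposition}\label{p: irrational}
If some \(a\in G\) has irrational rotation number, then \(G\) preserves a probability measure.
\end{proposition}

\begin{proof}
Suppose not, and take \(f,p,\lambda,U\) as in section \ref{s: length}. The ratios \(Df^n/\lambda^n\) are bounded above and below on \(U\). Let \(q\) be a large denominator of a convergent of the rotation number of \(a\), and let \(I\) be the short arc between \(p\) and \(a^q(p)\). The arcs \(a^i(I)\), \(0\leq i<q\), have disjoint interiors, and \(|\log Da^q|\) is bounded independently of \(q\) by Denjoy's inequality \cite[Ch.~VI]{Herman}. Disjointness bounds the distortion of these \(a^i\) on \(I\), so \(\sum_{i<q}Da^i(p)=O(1/|I|)\). Therefore \(d_p(e,a^q)=O(1/|I|)\).

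Let \(n\) be the largest integer with \(a^q(p)\in f^n(U)\), so that \(\lambda^n=O(|I|)\). Put \(u_q=f^{-n}a^qf^n\). Then \(u_q(p)\in U\), and \(Du_q(p)\) is bounded above and below. Moreover
\[d_p(e,u_q)\leq d_p(e,f^n)+\lambda^nd_p(e,a^q)+Du_q(p)\,d_{u_q(p)}(e,f^n)\]
is bounded, by \eqref{eq: ray}. By Lemma \ref{l: finiteness} the \(u_q\) take finitely many values. But their rotation numbers are pairwise distinct.
\end{proof}

A group is {\bf expanding} if for each \(x\in\Sc\) it has an element \(g\) with \(|Dg(x)|>1\). The next proof uses the lines of expansion of \cite{Deroin}.

\begin{proposition}\label{p: expanding}
If \(G\) is expanding, then it is one-ended and preserves no probability measure.
\end{proposition}

\begin{proof}
By compactness we can enlarge \(S\) so that \(\max_{s\in S}Ds\geq c\) everywhere, with \(c>1\). For every \(x\), each vertex is then the origin of a line of expansion at \(x\), that is, a path \((E_n)_{n\geq0}\) with \(h_x(E_{n+1})\geq c\,h_x(E_n)\). It satisfies \(d_x(E_0,E_n)=O(h_x(E_n))\).

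Let \((F_m)\) be another line at \(x\). For large \(n\), choose \(m\) with \(h_x(E_n)\leq h_x(F_m)\leq bh_x(E_n)\). Then \(d_x(E_n,F_m)=O(h_x(E_n))\), so \(F_mE_n^{-1}\) stays in a finite set, by \eqref{eq: similarity} and Lemma \ref{l: finiteness}. Given a finite nonempty set \(P\subset G\), all the lines at \(x\) therefore end in the same component \(\Omega(x)\) of the complement of \(P\).

Let \(M\) bound the derivatives of the elements of \(P\). If \(Dg(x)>M\), the lines at \(x\) starting from \(g\) avoid \(P\), so \(g\in\Omega(x)\). This condition is open in \(x\), so \(\Omega(x)\) is locally constant, and hence equal to a fixed component \(\Omega\). If \(g\notin\Omega\), all the lines starting from \(g\) meet \(P\). Thus \(Dg\leq Mc^{-l}\) everywhere, where \(l\) is the word distance from \(g\) to \(P\). Since \(\int Dg=1\), this bounds \(l\). So \(G\setminus\Omega\) is finite, and \(G\) is one-ended.

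The sum of \(Dg\) over the elements of word length at most \(n\) is everywhere at least \(c^n\). Integrating, we see that \(G\) has exponential growth. A group with an invariant probability measure would be virtually cyclic or abelian, by Proposition \ref{p: finite orbit} and the facts recalled before it.
\end{proof}

\section{Classification}\label{s: classification}

\begin{theorem}\label{t: classification}
Let \(r\in\{2,3,\ldots\}\cup\{\infty,\omega\}\), and let \(G\) be any subgroup of \(\Diff^r(\Sc)\) which is locally discrete in the \(C^r\) category. Then one of the following holds.
\begin{enumerate}
\item Every finitely generated subgroup of \(G\) is virtually free.
\item For some \(k\geq1\), the group \(G\) is \(C^r\) conjugate to a uniform lattice in \(\PGLk\), with its action on the \(k\)-fold covering of \(\R P^1\).
\item The group \(G\) is topologically conjugate to a group of isometries of \(\Sc\) containing an irrational rotation.
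\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that (1) fails. By Proposition \ref{p: reduction}, \(G^+\) contains a finitely generated one-ended group \(H\).

Assume first that \(H\) preserves a probability measure. It has no finite orbit by Proposition \ref{p: finite orbit}, so it contains an element \(a\) of irrational rotation number. After a topological conjugacy \(a\) is a rotation, and Lebesgue measure is its only invariant probability measure. By Proposition \ref{p: irrational}, applied to the groups \(\langle a,g\rangle\) with \(g\in G^+\), this measure is invariant by \(G^+\). By uniqueness and normality of \(G^+\), it is invariant by \(G\). This gives (3).

Otherwise \(H\) preserves a unique projective structure \(\sigma\), and is conjugate to a uniform lattice in \(\PGLk\), by Proposition \ref{p: projective} and Corollary \ref{c: lattice}. In particular \(H\) is expanding, because every point of the circle is a conical limit point of a cocompact Fuchsian group. For \(g\in G^+\), the group \(\langle H,g\rangle\) is then expanding as well. By Propositions \ref{p: expanding} and \ref{p: projective} it preserves a projective structure, which must be \(\sigma\). So \(\sigma\) is the only structure invariant by \(G^+\), and by normality \(G\) preserves it. The same conjugacy thus sends \(G\) to a subgroup of \(\PGLk\). This subgroup is discrete and contains a uniform lattice, which gives (2).
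\end{proof}

For \(r=\omega\) and finitely generated groups, the next statement is the theorem of \cite{Deroin}.

\begin{corollary}\label{c: expanding}
An expanding subgroup \(G\) of \(\Diff^r(\Sc)\) which is locally discrete in the \(C^r\) category is \(C^r\) conjugate to a uniform lattice in some \(\PGLk\).
\end{corollary}

\begin{proof}
The derivatives of elements of \(G\) at any point are unbounded, so \(G^+\) is expanding. By compactness it has a finitely generated expanding subgroup. Proposition \ref{p: expanding} then excludes (1) and (3).
\end{proof}

For \(r=\omega\), the following is the ``Missing Piece'' Conjecture \cite[Conjecture 1.11]{ABFKMMT}.

\begin{corollary}\label{c: missing piece}
A finitely generated subgroup of \(\Diff^r(\Sc)\) which is locally discrete in the \(C^1\) category is either virtually free and not expanding, or \(C^r\) conjugate to a uniform lattice in some \(\PGLk\).
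\end{corollary}

\begin{proof}
The group is locally discrete in the \(C^r\) category. A \(C^2\) diffeomorphism of irrational rotation number has positive iterates that converge to the identity in the \(C^1\) topology \cite{Herman,NT}, so (3) is excluded. Apply Theorem \ref{t: classification} and Corollary \ref{c: expanding}.
\end{proof}

A point \(x\) is non-expandable if \(|Dg(x)|\leq1\) for all \(g\in G\). A minimal finitely generated subgroup of \(\Diff^\omega_+(\Sc)\) has {\bf property \((\star)\)} if each non-expandable point is fixed by a nontrivial element. We use three known results on minimal finitely generated subgroups of \(\Diff^\omega_+(\Sc)\) without invariant probability measure.
\begin{itemize}
\item If there is a non-expandable point, the group is locally discrete in the \(C^1\) category (see \cite[\S2.2]{AFKMMNT} and \cite[\S2.2]{DKN18}).
\item If the group is free, it has property \((\star)\) \cite[Main Theorem]{DKN18}.
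\item Property \((\star)\) implies ergodicity for the Lebesgue measure \cite{DKN09}.
\end{itemize}

\begin{corollary}\label{c: ergodicity}
Every finitely generated group \(G\subset\Diff^\omega(\Sc)\) which acts minimally is ergodic for the Lebesgue measure. If it preserves the orientation and has no invariant probability measure, it has property \((\star)\).
\end{corollary}

\begin{proof}
A normal subgroup of finite index in \(G\) has no finite orbit, so it has a unique minimal set. This set is \(G\)-invariant, so the subgroup acts minimally. In particular we may assume \(G=G^+\). If \(G\) preserves a probability measure, it contains an element of irrational rotation number, and such a diffeomorphism is ergodic by the theorem of Katok and Herman \cite{Herman}.

Otherwise, let \(x\) be a non-expandable point. Then \(G\) is locally discrete in the \(C^1\) category and not expanding, hence virtually free by Corollary \ref{c: missing piece}. A free normal subgroup of finite index is finitely generated and minimal, and has no invariant probability measure. The point \(x\) is non-expandable for it, so one of its nontrivial elements fixes \(x\). This proves \((\star)\), and ergodicity follows.
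\end{proof}

\begin{remark}
Class \(C^2\) cannot be replaced by class \(C^{1+\alpha}\) with \(\alpha<1\). Deform a Fuchsian surface group slightly in \(\mathrm{SL}_3(\R)\), so that it divides a convex domain which is not an ellipse. For a small deformation the boundary of the domain is of class \(C^{1+\alpha}\), see \cite{Guichard}. The action on this curve is topologically conjugate to the Fuchsian one, hence locally discrete. But some element has multipliers at its two fixed points which are not inverse to each other, so there is no differentiable conjugacy to a Fuchsian group.
\end{remark}

\begin{remark}
For finite \(r\), case (3) of Theorem \ref{t: classification} cannot be omitted. Let \(\beta\) be the real root of \(\beta^3=\beta^2+\beta+1\), whose conjugates have modulus \(\beta^{-1/2}\), and let \(k_j\in\Z\) be the trace of \(\beta^j\). For \(\theta\in\Z[\beta]\), the distance from \(k_j\theta\) to \(\Z\) is \(O(k_j^{-1/2})\). Put \(u(x)=\sum_{j\geq1}k_j^{4/3-r}\cos(2\pi k_jx)\), and let \(\chi\) be a \(C^{r-1}\) circle diffeomorphism such that \(\log D\chi-u\) is constant. The maps \(g_\theta=\chi(\chi^{-1}+\theta)\) are of class \(C^r\), because \((\log Dg_\theta)\circ\chi=u(\cdot+\theta)-u\) is of class \(C^{r-1}\). They form a group isomorphic to \(\Z[\beta]/\Z\simeq\Z^2\). When \(\theta\neq0\) tends to \(0\), a Fourier coefficient with \(1/6\leq k_j|\theta|\leq1/2\) shows that the \(C^{r-1}\) norm of \(u(\cdot+\theta)-u\) tends to infinity. So the group is discrete in \(\Diff^r(\Sc)\). Being abelian and minimal, it is locally discrete in the \(C^r\) category.
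\end{remark}

\end{document}
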